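\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\G{\mathbb{G}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\calo{\mathcal{O}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{center}
{\Large\bf Logarithmic variance bounds and Gaussian fluctuations for random tilings of arbitrary simply connected domains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small{\bf Abstract.}
We consider the dimer model on an arbitrary finite simply connected part of a periodic weighted planar bipartite graph. This includes uniformly random lozenge and domino tilings. We prove that the height difference between two faces at distance $d$ has variance at most $C\log(2+d)$, where $C$ depends neither on the domain nor on the weights. This order is optimal, and it is the one predicted by the Gaussian free field conjecture of Kenyon and Okounkov. To our knowledge, the best previous bound for general domains was linear. It follows that in a domain of diameter $n$ the whole surface stays within $\calo(\log n)$ of its mean. For lozenge tilings we also obtain central limit theorems and moderate deviations at every liquid point, for the height and for the position of the $k$-th particle on a line. An application to minors of unitary invariant matrices with arbitrary spectrum is given.}
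\end{quote}

\section{Introduction and main results}\label{Intro}

This paper deals with the dimer model on a connected simple bipartite graph $\G$, drawn in the plane with bounded faces and carrying positive edge weights $\nu$. We assume that the graph, its black and white colouring and its weights are invariant under a lattice of translations $\Z e_1+\Z e_2$, and that the quotient is a finite graph with equally many black and white vertices.

A finite set $\Lambda$ of vertices is a {\it domain} if the induced subgraph $\G_\Lambda$ has a perfect matching, also called a dimer cover. The domain is {\it simply connected} if no cycle of $\G_\Lambda$ surrounds a vertex outside $\Lambda$. A random dimer cover $M$ of $\G_\Lambda$ is drawn from
\begin{equation}\label{model}
\P(M)=\frac1{Z_\Lambda}\,\nu(M),\qquad \nu(M)=\prod_{a\in M}\nu(a).
\end{equation}
With $\nu\equiv1$, the hexagonal and square lattices give uniformly random lozenge and domino tilings.

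A dimer cover is described by its height function. A {\it dual path} $\alpha$ is a sequence of steps from face to face, each across an edge, and $d(x,y)$ is the least number of steps from $x$ to $y$. The flux of a function $\omega$ on the edges is
\[
\Phi_\alpha(\omega)=\sum_{\text{steps of }\alpha}\pm\,\omega(a),
\]
where $a$ is the edge crossed and the sign is $+$ if its white end lies on the left. We identify covers with their indicator functions, fix one cover $M_0$, and set
\begin{equation}\label{height}
h(x)=\Phi_\alpha(M-M_0),
\end{equation}
where $\alpha$ runs from a distant face to the face $x$. Thus $h(x)$ is a signed count of the cycles of $M\triangle M_0$ around $x$. Other conventions differ from \eqref{height} by a deterministic function and a fixed factor. Let $\partial\Lambda$ be the set of all faces having a vertex outside $\Lambda$. If $\Lambda$ is simply connected, no cycle of $\G_\Lambda$ surrounds such a face, so $h=0$ on $\partial\Lambda$.

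The law of large numbers for $h$ is known for tilings of general domains, by the variational principle of Cohn, Kenyon and Propp \cite{CKP}. Kenyon and Okounkov \cite{KO} conjectured that in the liquid region the fluctuations are those of a Gaussian free field; see also \cite{Go}. In a domain of diameter $n$ one therefore expects the variance at a point, and also the largest deviation from the mean, to be at most of order $\log n$.

On the one hand, this picture has been confirmed in many special cases. We refer to \cite{KOS} for translation invariant measures, to \cite{K01,K08,BLR} for particular classes of boundary conditions without frozen regions, to \cite{P,BG,H20} for classes of polygons, and to \cite{CLR} for an approach through t-embeddings. Polylogarithmic concentration is known for almost planar boundary conditions \cite{CMT}. Concentration on the scale $n^{\delta}$ is known for polygons under assumptions on the arctic curve \cite{H21,AH}.

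On the other hand, little is known about fluctuations in a general domain. Aggarwal \cite{A} proved universality of the local statistics of lozenge tilings. For the size of the fluctuations, the best general estimate we know of is the martingale bound of Cohn, Elkies and Propp \cite{CEP}, which gives $\Var h(x)=\calo(n)$.

Our first result gives the logarithmic bound. It makes no assumption on the shape or regularity of the boundary, or on the limit shape.

\begin{theorem}\label{Var-Thm} ({\it Variance.})
There is a constant $C$, depending only on the graph $\G$ and its lattice of periods, such that for all periodic weights, all simply connected domains $\Lambda$ and all faces $x,y$,
\begin{equation}\label{main}
\Var\big(h(x)-h(y)\big)\le C\log\big(2+d(x,y)\big).
\end{equation}
In particular, $\Var h(x)\le C\log(2+d(x,\partial\Lambda))$.
\end{theorem}

\begin{theorem}\label{Rig-Thm} ({\it Rigidity.})
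In the setting of Theorem \ref{Var-Thm} the following hold.

$(i)$. Let $X=h(x)-h(y)$. For all $t>0$,
\[
\P\big(|X-\E X|\ge t\big)\le2\exp\Big(-\frac{t^2}{C\log(2+d(x,y))+t}\Big).
\]

$(ii)$. For each $A>0$ there is $C_A$ such that, if $\Lambda$ has diameter at most $n$ and $n\ge2$, then
\[
\P\Big(\max_x|h(x)-\E h(x)|\ge C_A\log n\Big)\le n^{-A}.
\]
\end{theorem}

\begin{remark}
The bound \eqref{main} passes to local limits. These include the liquid Gibbs measures for lozenge tilings, whose variance grows logarithmically \cite{KOS}, so the order is optimal. Periodicity cannot be dropped. In a $2n\times2n$ block of $\Z^2$, give weight $1$ to the edges of the $n$ concentric cycles and let all other weights tend to zero. Then the variance at the centre tends to $n/4$.
\end{remark}

We next turn to limit theorems for uniformly random lozenge tilings, in the setting of \cite{A}. The faces of the hexagonal lattice are now the vertices of the triangular lattice.

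\smallskip
{\bf (H)} $\mathfrak R\subset\mathbb R^2$ is a bounded simply connected open set with a piecewise smooth simple boundary. The $R_n$ are tileable regions of the triangular lattice, each bounded by a simple closed lattice path. After rescaling by $n^{-1}$, they converge to $\mathfrak R$, together with their boundaries and boundary height functions. The point $\mathfrak v\in\mathfrak R$ is {\it liquid}: near $\mathfrak v$ the limit shape of \cite{CKP} is $C^1$, with gradient in the interior of the triangle of allowed slopes. Finally, $v_n$ are lattice vertices with $v_n/n\to\mathfrak v$.
\smallskip

Identify the horizontal lattice line through $v_n$ with $\Z$, so that $v_n=0$. Let $l_n<0<r_n$ be the nearest points of $\partial R_n$ on this line. Put a particle at $j\in(l_n,r_n]$ if $[j-1,j]$ is the short diagonal of a lozenge, and let $x_1<x_2<\cdots$ be the particles. If there are fewer than $k$, set $x_k=r_n+1$. Let $\rho\in(0,1)$ be the density of this type of lozenge prescribed by the slope at $\mathfrak v$. Choose integers $k=k(n)$ with $k=\E\,\#(l_n,0]+\calo(1)$, and set
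\[
\sigma_n^2:=\Var h(v_n),\qquad
X_n:=\frac{h(v_n)-\E h(v_n)}{\sigma_n},\qquad
Y_n:=\frac{\rho\,x_k}{\sigma_n}.
\]

\begin{theorem}\label{CLT-Thm} ({\it Gaussian fluctuations.})
Assume {\rm(H)}. Then $\sigma_n\to\infty$ and $\sigma_n^2=\calo(\log n)$. Each of $X_n$ and $Y_n$ converges in distribution to $N(0,1)$.
\end{theorem}

\begin{theorem}\label{MDP-Thm} ({\it Moderate deviations.})
Assume {\rm(H)} and let $1\ll\gamma_n\ll\sigma_n$. Then each of $\{\gamma_n^{-1}X_n\}$ and $\{\gamma_n^{-1}Y_n\}$ satisfies the large deviation principle with speed $\gamma_n^2$ and rate function $x^2/2$.
\end{theorem}

Since Theorem \ref{Var-Thm} is uniform in the domain, it survives the continuous limit that leads to random matrices.

\begin{theorem}\label{Minor-Thm} ({\it Minors.})
Let $A$ be any $n\times n$ Hermitian matrix and let $W$ be a Haar unitary matrix. For an interval $I$, let $\#I$ be the number of eigenvalues in $I$ of the upper left $k\times k$ block of $WAW^*$. Then $\#I$ is distributed as a sum of independent Bernoulli variables, and
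\[
\Var(\#I)\le C\log\big(2+\min\{k,n-k\}\big)
\]
with an absolute constant $C$.
\end{theorem}

\begin{remark}
We do not prove convergence to the Gaussian free field, nor the expected asymptotics $\sigma_n^2\sim(2\pi^2)^{-1}\log n$. At a given liquid point our only lower bound is $\sigma_n\to\infty$. Also, Theorem \ref{Rig-Thm} gives concentration around the mean. Unlike \cite{H21,AH}, it does not estimate the distance from the mean to the limit shape.
\end{remark}

The proofs start from the principle used for eigenvalues by Gustavsson \cite{G05} and Zhang \cite{Z}. A particle position is encoded by a counting statistic. For a determinantal process with a Hermitian kernel, this statistic is a sum of independent Bernoulli variables \cite{HKPV}, so its variance governs both its fluctuations \cite{CL,So} and its moderate deviations \cite{DE}. In \cite{Z} the variance is then computed from Riemann--Hilbert asymptotics of the kernel.

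In a general domain no comparable asymptotics are available. Our main idea is to apply the Bernoulli representation a second time, in order to bound the variance itself. Put $V(x)=\Var h(x)$, and superpose independent covers of $\Lambda$ and of its translate by a period $e$. The characteristic function of $h(x)$ is exponentially small in $V(x)$, and this forces the mismatch between the two boundaries to have an exponentially small effect at $x$. The outcome is
\begin{equation}\label{Liou}
|V(x+e)-2V(x)+V(x-e)|\le Ce^{-cV(x)}.
\end{equation}
This is a discrete counterpart of Liouville's equation for the logarithm of the conformal radius. A maximum principle turns it into logarithmic growth.

Two ingredients have earlier sources. Comparing a random surface with its translate by exchanging parts of two samples goes back to Sheffield's cluster swapping \cite{Sh}. Superpositions for nearby boundary conditions are used in \cite{L}, and double dimer loops are counted through determinants in \cite{K14}. The reality of zeros in Proposition \ref{Bern} is closely related to the Harnack property of spectral curves \cite{KOS} and to total positivity on cylinders \cite{GP}. We do not claim that statement as new, but we include a direct proof.

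Section \ref{DD} establishes the Bernoulli representation, and Section \ref{Diff} proves a two-point version of \eqref{Liou}. Theorems \ref{Var-Thm} and \ref{Rig-Thm} follow in Section \ref{Log}. Sections \ref{Gauss}, \ref{MDP} and \ref{Minor} treat the remaining three theorems. Two combinatorial lemmas are proved in the Appendix.

{\bf Notation.} We write $\#I$ for the number of particles in $I$, and $f_n\ll g_n$ if $f_n/g_n\to0$. In Sections \ref{DD}--\ref{Log} and in the Appendix, the positive constants $C,c$ depend only on $\G$ and its lattice of periods. We set
\[
V(x)=\Var h(x),\qquad U(x,y)=\Var\big(h(x)-h(y)\big).
\]
Since $h$ changes by at most $1$ in each step, the triangle inequality in $L^2$ gives
\begin{equation}\label{Lip}
\begin{split}
|\sqrt{V(x)}-\sqrt{V(x')}|&\le d(x,x'),\\
|\sqrt{U(x,y)}-\sqrt{U(x',y')}|&\le d(x,x')+d(y,y').
\end{split}
\end{equation}

\section{Double dimers and the Bernoulli representation}\label{DD}

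For a closed dual path $\alpha$, with winding number $w(\alpha,v)$ around the vertex $v$, the divergence theorem reads
\begin{equation}\label{div}
\Phi_\alpha(\omega)=\sum_v\pm\,w(\alpha,v)\sum_{a\ni v}\omega(a),
\end{equation}
with $+$ for white and $-$ for black vertices. In particular, all dimer covers of a finite planar bipartite graph have the same flux through a given closed curve.

Let $\Gamma$ be any finite simple bipartite graph drawn on the sphere, with positive weights $\nu$ and at least one dimer cover. Take two points $x\ne y$ off $\Gamma$, and a simple curve $\alpha$ from $y$ to $x$ that avoids the vertices and crosses the edges transversally. Define the Laurent polynomial
\begin{equation}\label{Zdef}
Z(z)=\sum_M\nu(M)\,z^{\Phi_\alpha(M)}.
\end{equation}

The superposition $S=M+M'$ of two covers consists of doubled edges and vertex-disjoint cycles, which we call {\it loops}. Orient the edges of $M$ from white to black and those of $M'$ from black to white. The pairs $(M,M')$ with a given sum $S$ then correspond to the $2^{L(S)}$ orientations of the $L(S)$ loops. All these pairs have the same weight $\nu(S)=\prod_a\nu(a)^{S(a)}$.

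An oriented loop contributes its intersection number with $\alpha$ to $\Phi_\alpha(M-M')$. This is $\pm1$, according to the orientation, if the loop separates $x$ from $y$, and $0$ otherwise. Let $N(S)$ be the number of separating loops. Summing over orientations gives, for $r>0$,
\begin{equation}\label{cos}
|Z(re^{i\theta})|^2=\sum_S\nu(S)\,2^{L(S)}\,r^{\Phi_\alpha(S)}(\cos\theta)^{N(S)}.
\end{equation}
Hence $Z$ has no zero with positive real part.

The double cover of the sphere branched at $x$ and $y$ is again a sphere. Let $\widetilde\Gamma$ be the preimage of $\Gamma$, with the lifted colours and weights. Define $\widetilde Z$ by \eqref{Zdef} for $\widetilde\Gamma$ and one lift of $\alpha$.

\begin{lemma}\label{Cover}
We have $\widetilde Z(-z^2)=Z(z)Z(-z)$.
\end{lemma}
The proof is given in the Appendix.

\begin{proposition}\label{Bern}
All zeros of $Z$ in $\mathbb C\setminus\{0\}$ are real and negative. Consequently, under \eqref{model}, each height difference $X=h(x)-h(y)$ is distributed as an integer constant plus a sum of independent Bernoulli variables, and
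\begin{equation}\label{char}
|\E e^{i\theta X}|\le e^{-(1-\cos\theta)\Var X},\qquad\theta\in\mathbb R.
\end{equation}
\end{proposition}

{\bf Proof.} Suppose that $Z(-u)=0$ with $u\neq0$. By repeated use of Lemma \ref{Cover}, each of the numbers $-u^{2^j}$, $j\ge0$, is a zero of a Laurent polynomial of the form \eqref{Zdef}. By \eqref{cos}, ${\rm Re}\,u^{2^j}\ge0$ for all $j$. Write $\arg u=\varphi\in[-\pi/2,\pi/2]$. If $\varphi\ne0$, then $2^j|\varphi|\in(\pi/2,\pi]$ for some $j$, which is a contradiction. Thus $u>0$.

Now take $\Gamma=\G_\Lambda$, with one marked point in each of the two faces. It follows that $\E z^X=z^{k}\prod_i(1-q_i+q_iz)$ for some $k\in\Z$ and $q_i\in(0,1)$. This is the Bernoulli representation. It gives
\[
|\E e^{i\theta X}|^2=\prod_i\big(1-2q_i(1-q_i)(1-\cos\theta)\big)\le e^{-2(1-\cos\theta)\Var X},
\]
which is \eqref{char}. \hfill$\square$

\smallskip
Taking for $y$ a distant face shows that the proposition applies to $h(x)$ itself.

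Let $M,M'$ be independent samples of \eqref{model}, and let $N(x,y)$ be the number of loops separating the faces $x$ and $y$. Given $M+M'$, the orientations of the loops are independent and uniform. Therefore
\begin{equation}\label{loops}
\E N(x,y)=2U(x,y),\qquad \E\,2^{-N(x,y)}\le e^{-U(x,y)}.
\end{equation}
The inequality follows from \eqref{cos} and \eqref{char} with $r=1$ and $\theta=\pi/3$.

\section{Second differences of the variance}\label{Diff}

From now on $\Lambda$ is simply connected. We begin with a bound on edge correlations.

\begin{lemma}\label{Edge}
If $a$ is an edge of the face $x$ and $b$ is an edge of the face $y$, then
\[
|\Cov(M(a),M(b))|\le e^{-U(x,y)}.
\]
\end{lemma}

{\bf Proof.} With $M'$ an independent copy of $M$,
\[
2\Cov(M(a),M(b))=\E\big[(M(a)-M'(a))(M(b)-M'(b))\big].
\]
Given $M+M'$, the product has mean zero unless $a$ and $b$ lie on the same loop, in which case it equals $\pm1$. In that case every other loop is disjoint from this one, and so has $x$ and $y$ on the same side. Thus $N(x,y)\le1$. By \eqref{loops}, this event has probability at most $2e^{-U(x,y)}$. \hfill$\square$

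\smallskip
We now compare $\Lambda$ with a translate. Fix $e\in\{\pm e_1,\pm e_2\}$. For every face $x$ choose a dual path $p_x$ from $x$ to $x+e$, in a way that commutes with the lattice of periods. Let $\ell$ be the largest length of these paths.

Let $\Lambda'$ and $M_0'$ be the translates of $\Lambda$ and $M_0$ by $-e$. For the rest of this section, $M'$ is a random cover of $\G_{\Lambda'}$, independent of $M$, and $h'$ is its height function relative to $M_0'$. Since the weights are periodic,
\begin{equation}\label{shift}
(h'(x))_x\ \text{ has the same law as }\ (h(x+e))_x.
\end{equation}

The sum $M+M'$ now consists of doubled edges, loops, and {\it open paths}, whose ends are the vertices of $\Lambda\triangle\Lambda'$. Let $\F$ be the $\sigma$-algebra generated by $M+M'$. Along an open path the edges alternate between $M$ and $M'$, and the end vertex decides which comes first. Hence $M-M'$ is $\F$-measurable off the loops.

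A loop lies in both $\G_\Lambda$ and $\G_{\Lambda'}$, and exchanging $M$ and $M'$ along it preserves $\nu(M)\nu(M')$. So, given $\F$, the orientations of the loops are again independent and uniform. If $N(x)$ is the number of loops surrounding $x$, then
\begin{equation}\label{decomp}
h(x)-h'(x)=\eta(x)+\sum_{i=1}^{N(x)}\varepsilon_i,\qquad
\eta(x):=\E\big[h(x)-h'(x)\,\big|\,\F\big],
\end{equation}
where the $\varepsilon_i$ are independent uniform signs given $\F$.

There may be many open paths, but their net effect on the height is bounded.

\begin{lemma}\label{Eta}
There is $m\ge1$, depending only on $\G$ and its lattice of periods, such that $|\eta(x)|\le m$ for all $x$, almost surely.
\end{lemma}
The proof is given in the Appendix.

\begin{lemma}\label{Open}
If $a$ is an edge of the face $x$, then
\[
\P(a\text{ lies on an open path})\le2e^{-cV(x)}.
\]
\end{lemma}

{\bf Proof.} Both $\Lambda$ and $\Lambda'$ are simply connected, so a loop surrounds only vertices of $\Lambda\cap\Lambda'$. An open path is disjoint from the loops and ends in $\Lambda\triangle\Lambda'$. It therefore lies outside every loop. Hence the event in question implies $N(x)=0$.

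Take $\theta=\pi/(3m)$. Then $\cos\theta>0$, and $\cos(\theta\eta(x))\ge\frac12$ by Lemma \ref{Eta}. By \eqref{decomp},
\[
{\rm Re}\,\E e^{i\theta(h(x)-h'(x))}
=\E\big[\cos(\theta\eta(x))(\cos\theta)^{N(x)}\big]\ge\tfrac12\,\P(N(x)=0).
\]
By independence and \eqref{char}, the left-hand side is at most $|\E e^{i\theta h(x)}|\le e^{-(1-\cos\theta)V(x)}$. \hfill$\square$

\smallskip
The following is the central estimate of the paper.

\begin{proposition}\label{Second}
For all faces $x,y$ and all $e\in\{\pm e_1,\pm e_2\}$,
\begin{equation}\label{Liou2}
\begin{split}
&|U(x+e,y)-2U(x,y)+U(x-e,y)|\\
&\qquad\le C\big(1+\sqrt{U(x,y)}\big)e^{-cV(x)}+Ce^{-cU(x,y)}.
\end{split}
\end{equation}
In particular, \eqref{Liou} holds.
\end{proposition}

{\bf Proof.} Put
\[
A=h(x)-h(x-e),\qquad B=h(x)+h(x-e)-2h(y),
\]
and define $A',B'$ in the same way from $h'$. Using \eqref{shift} for the second line,
\begin{align*}
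\Cov(A,B)&=U(x,y)-U(x-e,y),\\
\Cov(A',B')&=U(x+e,y+e)-U(x,y+e).
\end{align*}
Replacing $y+e$ by $y$ in the last expression gives
\[
U(x+e,y)-U(x,y)=\Cov(A',B')+2\Cov\big(h(x+e)-h(x),\,h(y+e)-h(y)\big).
\]
Since $(A,B)$ and $(A',B')$ are independent,
\[
\Cov(A,B)-\Cov(A',B')=\Cov(A-A',B+B').
\]
So the second difference in \eqref{Liou2} equals $2I_1-I_2$, where
\[
I_1=\Cov\big(\Phi_{p_x}(M),\Phi_{p_y}(M)\big),\qquad I_2=\Cov(A-A',B+B').
\]

The term $I_1$ is a signed sum of at most $\ell^2$ edge covariances. The edges belong to faces $x',y'$ within distance $\ell$ of $x,y$ respectively, and $U(x',y')\ge\frac12U(x,y)-C$ by \eqref{Lip}. Lemma \ref{Edge} yields
\begin{equation}\label{I1}
|I_1|\le Ce^{-U(x,y)/2}.
\end{equation}

For $I_2$, note that $B+B'$ is a function of $M+M'$, and so is $\F$-measurable. Also, $A-A'$ differs from $\Phi_{p_{x-e}}(M-M')$ by a deterministic constant. Therefore
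\[
I_2=\Cov(J,B+B'),\qquad J:=\E\big[\Phi_{p_{x-e}}(M-M')\,\big|\,\F\big].
\]
We have $|J|\le\ell$, and $J=0$ unless $p_{x-e}$ crosses an edge of an open path. By Lemma \ref{Open} and \eqref{Lip}, $\E J^2\le Ce^{-cV(x)}$. By \eqref{shift} and \eqref{Lip}, $\Var(B+B')\le C(1+U(x,y))$. The Cauchy--Schwarz inequality then gives
\[
|I_2|\le C\big(1+\sqrt{U(x,y)}\big)e^{-cV(x)}.
\]
Together with \eqref{I1}, this proves \eqref{Liou2}.

For $y\in\partial\Lambda$ we have $U(\cdot,y)=V$, and \eqref{Liou} follows after decreasing $c$. \hfill$\square$

\section{Logarithmic bounds}\label{Log}

We integrate the inequalities above by a maximum principle in one variable.

\begin{lemma}\label{Barrier}
Let $u:\{0,1,2,\dots\}\to[0,\infty)$ be bounded, and let $A,B,\kappa>0$. Suppose that
\[
u(t+1)-2u(t)+u(t-1)\ge-Ae^{-\kappa u(t)}
\]
for every $t\ge1$ with $u(t)\ge B\log(t+2)$. Then, with $K=\max\{B,2/\kappa,2A\}$,
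\[
u(t)\le u(0)+K\log(t+2)\qquad\text{for all }t\ge0.
\]
\end{lemma}

{\bf Proof.} The function $f(t)=u(t)-u(0)-K\log(t+2)$ is negative at $0$ and tends to $-\infty$. If the claim fails, $f$ attains a positive maximum at some $t\ge1$. At this point $u(t)>K\log(t+2)$, so the hypothesis gives
\[
u(t+1)-2u(t)+u(t-1)\ge-A(t+2)^{-2}.
\]
But the second difference of $f$ at a maximum is nonpositive, so
\[
u(t+1)-2u(t)+u(t-1)\le K\log\big(1-(t+2)^{-2}\big)\le-K(t+2)^{-2}.
\]
This contradicts $K>A$. \hfill$\square$

\smallskip
The constant $K$ does not involve $\sup u$. This is why our bounds do not depend on the size of the domain.

\begin{proposition}\label{Slow}
There is a constant $K$, depending only on $\G$ and its lattice of periods, such that for all faces $x$, all $t\in\Z$ and $j=1,2$,
\begin{equation}\label{slow}
|V(x+te_j)-V(x)|\le K\log(|t|+2).
\end{equation}
\end{proposition}

{\bf Proof.} For $e=\pm e_j$, the function $u(t)=V(x+te)$ is bounded because $\Lambda$ is finite. By \eqref{Liou} and Lemma \ref{Barrier}, $V(x+te)\le V(x)+K\log(t+2)$ for $t\ge0$. The opposite inequality follows by starting from $x+te$ and moving in the direction $-e$. \hfill$\square$

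\smallskip
{\bf Proof of Theorem \ref{Var-Thm}.} Fix a face $y$ and $e\in\{\pm e_1,\pm e_2\}$. The function $u(t)=U(y+te,y)$ is bounded, and $u(0)=0$. By \eqref{slow},
\[
u(t)\le2V(y+te)+2V(y)\le4V(y+te)+2K\log(t+2).
\]
So if $u(t)\ge4K\log(t+2)$, then $V(y+te)\ge u(t)/8$. For such $t$, Proposition \ref{Second} with $x=y+te$ gives
\[
|u(t+1)-2u(t)+u(t-1)|\le Ce^{-cu(t)}.
\]
Lemma \ref{Barrier} with $B=4K$ now yields
\begin{equation}\label{line}
U(y+te,y)\le C\log(t+2),\qquad t\ge0.
\end{equation}

For general $x,y$, choose integers $t_1,t_2$ with $d(x,y+t_1e_1+t_2e_2)\le C$ and $|t_1|+|t_2|\le C(1+d(x,y))$. Since $\sqrt U$ obeys the triangle inequality, \eqref{main} follows from \eqref{Lip} and two applications of \eqref{line}. The last assertion is the case $y\in\partial\Lambda$. \hfill$\square$

\smallskip
{\bf Proof of Theorem \ref{Rig-Thm}.} $(i)$. By Proposition \ref{Bern}, Bernstein's inequality applies to $X$ and gives
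\[
\P(|X-\E X|\ge t)\le2\exp\Big(-\frac{t^2}{2\Var X+2t/3}\Big).
\]
It remains to insert \eqref{main}.

$(ii)$. There are at most $Cn^2$ faces outside $\partial\Lambda$, each within distance $Cn$ of $\partial\Lambda$. For each of them apply $(i)$ with $y$ a nearest face of $\partial\Lambda$ and $t=C_A\log n$. A union bound finishes the proof if $C_A$ is large. \hfill$\square$

\section{Gaussian fluctuations}\label{Gauss}

In this section and the next we assume (H). Let $\mu$ be the ergodic translation invariant Gibbs measure on lozenge tilings of the plane whose slope is that of the limit shape at $\mathfrak v$. We use two known results. Neither was needed for Theorems \ref{Var-Thm} and \ref{Rig-Thm}.

\begin{theorem}\label{Agg} (\cite{A})
For any lattice vertices $w_n$ with $w_n/n\to\mathfrak v$, the uniformly random tiling of $R_n$, seen from $w_n$, converges locally in distribution to $\mu$.
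\end{theorem}

\begin{theorem}\label{Rough} (\cite[Section 4]{KOS}, \cite[Chapters 8 and 9]{Sh})
The measure $\mu$ is a rough phase: in the superposition of two independent samples of $\mu$, each face is almost surely surrounded by infinitely many loops.
\end{theorem}

All edges of the hexagonal lattice crossed by a horizontal lattice line have their white end on the same side. Hence, for $l_n<t\le r_n$,
\begin{equation}\label{count}
\#(l_n,t]=\pm h(t)+\text{const},\qquad \{x_k\le t\}=\{\#(l_n,t]\ge k\},
\end{equation}
where the constant is deterministic. Note also that $\min\{-l_n,r_n\}\ge cn$ for large $n$. We first estimate the expectation and variance of this counting statistic.

\begin{proposition}\label{EV}
We have $\sigma_n\to\infty$ and $\sigma_n^2=\calo(\log n)$. If $t_n$ are integers with $t_n=\calo(\sigma_n^2)$, and $I_n=(l_n,t_n]$, then
\[
\E(\#I_n)=k+\rho\,t_n(1+o(1))+\calo(1),\qquad \Var(\#I_n)=\sigma_n^2(1+o(1)).
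\]
\end{proposition}

{\bf Proof.} The upper bound on $\sigma_n$ is Theorem \ref{Var-Thm}. By \eqref{loops}, $2\sigma_n^2$ is the expected number of loops around $v_n$ for two independent tilings of $R_n$. For fixed $r$, the number of such loops lying within distance $r$ of $v_n$ is a bounded local function of the pair. By Theorem \ref{Agg}, its expectation converges to the corresponding one under $\mu\otimes\mu$. By Theorem \ref{Rough} and monotone convergence, this limit tends to infinity with $r$. Thus $\sigma_n\to\infty$.

Next, $t_n=\calo(\log n)=o(n)$. Theorem \ref{Agg} holds for every sequence $w_n$, so the probability of a particle at $j$ tends to $\rho$ uniformly in $|j|\le|t_n|$. Summing over $j$ gives the expectation. Finally, by \eqref{count} and \eqref{slow},
\[
|\Var(\#I_n)-\sigma_n^2|\le K\log(|t_n|+2)=\calo(\log\sigma_n),
\]
which gives the variance. \hfill$\square$

\smallskip
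{\bf Proof of Theorem \ref{CLT-Thm}.} A Bernoulli variable $B$ satisfies $\E|B-\E B|^3\le\Var B$. So if $X$ is a constant plus a sum of independent Bernoulli variables, Taylor's formula gives
\begin{equation}\label{cgf}
\log\E e^{\lambda(X-\E X)}=\Big(\frac{\lambda^2}2+\calo(|\lambda|^3)\Big)\Var X,
\qquad\lambda\in\mathbb C,\ |\lambda|\le\tfrac12,
\end{equation}
with an absolute implied constant. By Proposition \ref{Bern} this applies to $h(v_n)$. Taking $\lambda=is/\sigma_n$ with $s\in\mathbb R$ proves the claim for $X_n$.

For $Y_n$, fix $\xi\in\mathbb R$. Let either $\gamma_n\equiv1$ or $1\ll\gamma_n\ll\sigma_n$, and set
\[
t_n=\lfloor\xi\gamma_n\sigma_n/\rho\rfloor,\qquad
S_n=\frac{\#I_n-\E(\#I_n)}{\sqrt{\Var(\#I_n)}}.
\]
By \eqref{count} and Proposition \ref{EV},
\begin{equation}\label{dual}
\{Y_n\le\gamma_n\xi\}=\{\#I_n\ge k\}=\big\{S_n\ge-\gamma_n(\xi+o(1))\big\},
\end{equation}
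where the $o(1)$ term is deterministic. By \eqref{cgf}, $S_n$ converges in distribution to $N(0,1)$. The claim for $Y_n$ follows from \eqref{dual} with $\gamma_n\equiv1$. \hfill$\square$

\section{Moderate deviations}\label{MDP}

{\bf Proof of Theorem \ref{MDP-Thm}.} For $s\in\mathbb R$, take $\lambda=s\gamma_n/\sigma_n$ in \eqref{cgf}. Since $\lambda\to0$,
\[
\gamma_n^{-2}\log\E e^{s\gamma_nX_n}\to s^2/2.
\]
The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} gives the assertion for $\gamma_n^{-1}X_n$. The same argument applies to $\gamma_n^{-1}S_n$. By \eqref{dual}, for every $\xi>0$,
\[
\lim_{n\to\infty}\gamma_n^{-2}\log\P(\gamma_n^{-1}Y_n>\xi)
=\lim_{n\to\infty}\gamma_n^{-2}\log\P(\gamma_n^{-1}Y_n\le-\xi)=-\frac{\xi^2}2.
\]

A closed set not containing $0$ lies in the union of these two tails for every $\xi$ smaller than its distance from $0$. This gives the large deviation upper bound. For $0<\xi<\xi'$, the probability of $(\xi,\xi']$ is a difference of two tail probabilities, of which the first dominates, so it has rate $\xi^2/2$. Negative intervals are treated in the same way, and each neighbourhood of $0$ has probability tending to $1$. This gives the lower bound for open sets. \hfill$\square$

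\section{Minors of unitary invariant matrices}\label{Minor}

We use the following classical fact \cite{Ba}. Suppose that $A$ has simple eigenvalues $\lambda_1<\dots<\lambda_n$. Then the eigenvalues $\lambda^j_1\le\dots\le\lambda^j_j$ of the upper left $j\times j$ blocks of $WAW^*$, $1\le j<n$, are uniformly distributed on the Gelfand--Tsetlin polytope
\[
\lambda_i^{j+1}\le\lambda_i^j\le\lambda_{i+1}^{j+1},\qquad\lambda^n_i=\lambda_i.
\]

{\bf Proof of Theorem \ref{Minor-Thm}.} The case $k=n$ is trivial, so let $k<n$. Suppose first that the spectrum is simple. After an affine change, it lies in $(0,1)$.

For large $L$, consider the lattice trapezoid between the horizontal lines $0$ and $n$ whose section on line $j$ has length $L+j$. Remove the $n$ triangles resting on the unit segments of the top side with numbers $\lceil L\lambda_i\rceil$. Each removed triangle is adjacent to the exterior, so the resulting domain is simply connected. Recording the particles on each line identifies its tilings with the integer arrays satisfying
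\[
x_i^{j+1}\le x_i^j<x_{i+1}^{j+1},\qquad x_i^n=\lceil L\lambda_i\rceil;
\]
see \cite{Go,P}. As $L\to\infty$, the array $(x_i^j/L)$ therefore converges in distribution to $(\lambda_i^j)$. Since $\lambda_i^k$ has no atoms, the number $T_L$ of indices $i$ with $x_i^k/L\in I$ converges in distribution to $\#I$.

Up to a sign and a constant, $T_L$ is the height difference between two points of line $k$. Both are within distance $\min\{k,n-k\}$ of the boundary. By Theorem \ref{Var-Thm},
\[
\Var T_L\le C\log(2+\min\{k,n-k\}).
\]
By Proposition \ref{Bern}, the polynomial $\E z^{T_L}$ has only real zeros. Since $0\le T_L\le k$, both properties pass to the limit, the second by Hurwitz's theorem. A probability generating polynomial with only real zeros is a product of Bernoulli factors. This proves the theorem for simple spectrum.

A general $A$ is a limit of matrices with simple spectrum. The counts converge almost surely if the endpoints of $I$ avoid the countably many atoms of the limiting eigenvalues. The indicator of any interval is a pointwise limit of indicators of such intervals. Two further passages to the limit complete the proof. \hfill$\square$

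\section{Appendix}

{\bf Proof of Lemma \ref{Cover}.} We have
\[
Z(z)Z(-z)=\sum_{M,M'}\nu(M)\nu(M')\,z^{\Phi_\alpha(M+M')}(-1)^{\Phi_\alpha(M')}.
\]
Reversing a separating loop changes $\Phi_\alpha(M')$ by $\pm1$, so the terms with $N(S)>0$ cancel. If $N(S)=0$, then $\Phi_\alpha(M)=\Phi_\alpha(M')=\frac12\Phi_\alpha(S)$. Hence
\begin{equation}\label{graeffe}
Z(z)Z(-z)=\sum_{S:\,N(S)=0}\nu(S)\,2^{L(S)}(-z^2)^{\Phi_\alpha(S)/2}.
\end{equation}

Given a cover $\widetilde M$ of $\widetilde\Gamma$, let $S(a)$ be the number of lifts of the edge $a$ that belong to $\widetilde M$. Then $S$ sums to $2$ around each vertex of $\Gamma$. So it consists of doubled edges and disjoint cycles, and the cycles have even length. Thus $S$ is a superposition of two covers, and $\nu(\widetilde M)=\nu(S)$. We count the covers $\widetilde M$ over a given $S$, one component at a time.

$(i)$. Over a doubled edge both lifts are used, so there is one choice.

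$(ii)$. A non-separating loop lifts to two disjoint cycles. Either perfect matching of the first may be used, and the second must then carry the complementary one. There are two choices.

$(iii)$. A separating loop of length $2j$ lifts to one cycle of length $4j$. The deck transformation rotates this cycle by $2j$ steps, and so preserves each of its two perfect matchings. Each of these uses both lifts of an edge or neither. So no cover lies over such a loop.

The count is therefore $2^{L(S)}$ if $N(S)=0$, and $0$ otherwise.

Finally, let $\alpha_1,\alpha_2$ be the two lifts of $\alpha$. Then $\Phi_{\alpha_1}(\widetilde M)+\Phi_{\alpha_2}(\widetilde M)=\Phi_\alpha(S)$. The lifts have the same endpoints, so by \eqref{div} the difference of the two fluxes does not depend on $\widetilde M$. It vanishes when $\widetilde M$ is the full preimage of a cover of $\Gamma$. Hence $\Phi_{\alpha_1}(\widetilde M)=\frac12\Phi_\alpha(S)$ always, and the right-hand side of \eqref{graeffe} equals $\widetilde Z(-z^2)$. \hfill$\square$

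\medskip
{\bf Proof of Lemma \ref{Eta}.} The quotient of $\G$ by its periods is connected and bipartite, with colour classes of equal size. So there is a periodic real function $\omega_0$ on the edges that sums to $1$ around every vertex. We fix one, independently of $\Lambda$ and $\nu$, and set
\[
g(x)=\Phi_{p_x}(M_0-\omega_0),\qquad\text{so that}\qquad |g(x)|\le g_0:=\ell\,(1+\max|\omega_0|).
\]

For a step $s$ from a face $x$ to a face $x'$, let $\beta_s$ be the closed dual path that follows $s$, then $p_{x'}$, then $s+e$ backwards, and then $p_x$ backwards. There are finitely many such paths up to translation. So there is a constant $r$ such that every vertex around which $\beta_s$ winds belongs to a face within distance $r$ of $x$. Call $x$ {\it deep} if $d(x,\partial\Lambda)>r$. There are finitely many deep faces.

If $x$ is not deep, then $|h(x)|\le r$, and $|h'(x)|\le r+\ell$ by \eqref{shift}. Thus
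\begin{equation}\label{shallow}
|\eta(x)|\le2r+\ell.
\end{equation}

Suppose that $x$ is deep. Then $\beta_s$ winds only around vertices of $\Lambda$, and $M_0-\omega_0$ sums to zero around each of them. By \eqref{div}, $\Phi_{\beta_s}(M_0-\omega_0)=0$. Since $\omega_0$ is periodic and $\Phi_{s+e}(M_0)=\Phi_s(M_0')$, this says that
\[
\Phi_s(M_0-M_0')=g(x)-g(x').
\]
By \eqref{height}, the increment of $h-h'$ along $s$ is $\Phi_s(M-M')-\Phi_s(M_0-M_0')$. Taking conditional expectations,
\[
(\eta-g)(x')-(\eta-g)(x)=\E\big[\Phi_s(M-M')\,\big|\,\F\big].
\]
The right-hand side vanishes unless $s$ crosses an open path. So $\eta-g$ is unchanged by any step that starts at a deep face and crosses no open path.

Now fix a deep face $x$, and consider the set of faces that can be reached from $x$ without crossing an open path. Suppose this set were finite. The edges separating it from its complement would form a finite nonempty subgraph with all degrees even, which contains a cycle. But all these edges lie on open paths, and the open paths are disjoint and contain no cycle. Hence the set is infinite, and it contains a face that is not deep.

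Follow a dual path from $x$ to such a face, crossing no open path, and stop at the first face $y$ that is not deep. Then $\eta(x)-g(x)=\eta(y)-g(y)$. By \eqref{shallow}, the lemma holds with $m=2r+\ell+2g_0$. \hfill$\square$

\end{document}
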